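\documentclass[11pt,a4paper]{article}
\usepackage{amsfonts,amssymb,amsmath,amsthm}

\newtheorem{lem}{Lemma}[section]
\newtheorem{cor}[lem]{Corollary}
\newtheorem{thm}[lem]{Theorem}
\newtheorem{prop}[lem]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[lem]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[lem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\ep}{\varepsilon}
\newcommand{\M}{\mathcal{M}}
\newcommand{\Ha}{\mathcal{H}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\s}{\mathfrak{s}}
\newcommand{\rr}{\mathfrak{r}}
\newcommand{\B}{\mathbf{B}}
\newcommand{\bb}{\mathbf{b}}
\newcommand{\n}{\nabla}
\newcommand{\Sb}{\overline{\Sigma}}
\DeclareMathOperator{\spt}{spt}

\title{\bf MULTIPLICITY ONE FOR MOTION BY MEAN CURVATURE WITH GENERIC INITIAL DATA IN ALL DIMENSIONS}
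\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the singularities of an interface moving by mean curvature in $\R^N$. Ilmanen conjectured that several sheets of the interface cannot merge at a singularity, and Bamler and Kleiner proved this for $N=3$. We consider an arbitrary dimension and the level sets of an arbitrary smooth initial datum. For all levels outside a set of Hausdorff dimension zero, we prove that every point of the flow, at every time, has a tangent flow of multiplicity one which is smooth away from a set of dimension at most $N-8$. Such tangent flows describe the interface at all but an arbitrarily small proportion of scales. We make no assumption on convexity, entropy or curvature.
\end{abstract}

\section{Introduction}

Consider a population whose density is attracted by two stable states. It soon splits into crowded and empty patches, bounded by thin transition layers. The layers then move, and sooner or later patches pinch off or disappear. One would like to know whether the boundary is still a single layer at such moments, or whether several layers can be pressed together.

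An example is the chemotaxis-growth system
\[
(P^\ep)\quad\begin{cases}
u_t=\Delta u-\n\cdot(u\n\chi(v))+\ep^{-2}u(1-u)(u-\frac12+\ep\alpha),\\
0=\Delta v+u-\gamma v .
\end{cases}
\]
Its singular limit was obtained by Bonami, Hilhorst, Logak and Mimura \cite{BHLM} for prepared data, and by Alfaro \cite{Al} for a general initial datum $u_0$. By \cite{Al}, a single layer of thickness $O(\ep)$ forms around the level set $\{u_0=1/2\}$. It then follows the law $V_n=-(N-1)\kappa+\partial_n\chi(v)+\sqrt2\alpha$, as long as this law has a smooth solution. When $\chi$ is constant and $\alpha=0$, the first equation is the Allen--Cahn equation, and the law is motion by mean curvature:
\[
(P^0)\qquad V_n=-(N-1)\kappa\quad\text{on }\Gamma_t\subset\R^N .
\]
In this case the limit is known past singularities. It is described by the level set flow \cite{ESS}, and by a Brakke flow \cite{I1}, that is, by an evolving varifold whose multiplicity counts the layers.

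Our question then becomes a question about $(P^0)$. Blow-ups at a singular point are self-similar \cite{Hu,I3}, and Ilmanen's \emph{multiplicity one conjecture} \cite{I3} asserts that they consist of a single sheet. White \cite{W1,W2} proved it for mean convex interfaces. For surfaces in $\R^3$ it was proved by Bamler and Kleiner \cite{BK}, after partial results in \cite{LW,Su}. Their proof relies on tools that are specific to surfaces. Han and Wang \cite{HW} treat flows with bounded total curvature.

In higher dimensions the question remains a basic obstacle even for generic data. Evans and Spruck \cite{ES4} showed that almost every level set has unit density almost everywhere, but this says nothing about blow-ups at singular points. The generic regularity theorems of Chodosh, Mantoulidis and Schulze \cite{CMS} assume either that the entropy is at most $2$ or that a multiplicity one property holds. Park \cite{Pa} excludes minimizing quadratic cones from generic flows, provided that they have multiplicity one.

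Our aim is to prove a multiplicity one theorem for generic data in every dimension. Let $N\ge3$ and let $u_0\in C^\infty(\R^N)$ be constant outside a compact set. Let $g$ be the viscosity solution of the level set equation of $(P^0)$ with initial datum $u_0$, see \cite{CGG,ES1}. For $s\in\R$, the set
\[
\Gamma^s=\{(x,t)\in\R^N\times(0,\infty):\ g(x,t)=s\}
\]
is the level set flow of $\Gamma^s_0=\{u_0=s\}$. It depends only on $\Gamma_0^s$.

We refer to \cite{I2} for integral Brakke flows. If $\mu=(\mu_t)$ is such a flow and $X_0$ is a point of its support, we write $\mu^\tau$ for the flow obtained by moving $X_0$ to the origin and dilating parabolically by the factor $e^{\tau/2}$. The next lemma comes from \cite{Hu,I3}.

\begin{lem}
Let $\mu$ have bounded area ratios, and let $X_0$ lie after the initial time. Every sequence $\tau_i\to\infty$ has a subsequence along which $\mu^{\tau_i}$ converges. For $t<0$ the limit is $\sqrt{|t|}\,W$, where $W$ is an integral varifold that is stationary for the weighted area $\int e^{-|x|^2/4}$.
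\end{lem}

We call $W$ a \emph{tangent flow} at $X_0$. A \emph{regular shrinker} in $\R^N$ is a connected smooth embedded hypersurface $\Sigma$, satisfying $\vec H+x^\perp/2=0$, such that $\Sb\setminus\Sigma$ has Hausdorff dimension at most $N-8$. For $N\le7$ this means that $\Sb=\Sigma$. We write $|\Sigma|$ for the associated varifold of multiplicity one.

\begin{defi}\label{simple}
The point $X_0$ is \emph{simple} if for every $\theta>0$ there is a measurable set $\T\subset(0,\infty)$ with
\[
\liminf_{L\to\infty}\frac{|\T\cap[0,L]|}{L}\ge1-\theta,
\]
such that every tangent flow obtained along a sequence $\tau_i\in\T$ equals $|\Sigma|$ for some regular shrinker $\Sigma$.
\end{defi}

Our main theorem covers all points and all times, including those after the first singularity.

\begin{thm}[Generic multiplicity one]\label{main}
There is a set $\mathcal E\subset\R$ of Hausdorff dimension zero such that the following holds for all $s\notin\mathcal E$. The set $\Gamma^s_0$ is a smooth closed hypersurface, possibly empty. The set $\Gamma^s$ is the support, in $\{t>0\}$, of an integral Brakke flow starting from $|\Gamma^s_0|$. Every point of $\Gamma^s$ is simple.

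In particular, every point of $\Gamma^s$ has a tangent flow which is a regular shrinker of multiplicity one.
\end{thm}

Every closed embedded hypersurface is a regular level set of some $u_0$, so the theorem applies to arbitrarily small smooth perturbations of it. For a single blow-up we obtain the following.

\begin{cor}[Unique and flat tangent flows]\label{flat}
Let $s\notin\mathcal E$ and $X_0\in\Gamma^s$. If the tangent flow at $X_0$ is unique up to rotations, then it is a regular shrinker of multiplicity one. If each tangent flow at $X_0$ is supported in a hyperplane, then $\Gamma^s$ is a smooth flow near $X_0$.
\end{cor}

The second theorem needs no genericity. It says that a singularity which is not simple must be unstable at a faster than polynomial rate.

\begin{thm}[Instability]\label{instab}
Let $(\Gamma_t)_{0\le t<T}$ be a smooth solution of $(P^0)$ made of closed embedded hypersurfaces, with second fundamental form $A$. Let $\phi$ solve the linearized equation $\phi_t=\Delta\phi+|A|^2\phi$ with $\phi(\cdot,0)=1$. If $\int_{\Gamma_t}\phi\le C(T-t)^{-C}$ for some constant $C$, then every point reached by the flow at time $T$ is simple.
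\end{thm}

\begin{rem}
Theorem \ref{main} falls short of Ilmanen's conjecture in two respects. It omits the levels in $\mathcal E$. Also, if the tangent flow at a point is not unique, it gives no information along sparse sequences of scales. For $N=3$ the result of \cite{BK} is stronger.

We do not treat the chemotactic drift. The restriction to $\alpha=0$ is necessary: if $\alpha>0$, two large balls grow until they touch, which produces a double hyperplane in a way that is stable under perturbation.
\end{rem}

Three ideas are taken from earlier work. Bamler and Kleiner \cite{BK} use the logarithm of a separation function as a super-solution. The growth of positive solutions of the linearized equation underlies the theory of generic flows \cite{CM,CCMS,CMS}; in \cite{CMS} it is also linked to the regularity of shrinkers of low entropy. The approximation by graphs and its $L^1$ curvature bound are due to Evans and Spruck \cite{ES1,ES4}. The new ingredient is Proposition \ref{key}, which controls the separation by an arbitrarily small power of a solution of the linearized equation. It requires no description of the necks that join the sheets.

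The paper is arranged as follows. Section \ref{s:prel} gives a formal argument and collects the tools. Section \ref{s:comp} proves a comparison principle for the separation between sheets. In Section \ref{s:sep} we construct a super-solution and deduce that the sheets are well separated at most scales. Section \ref{s:proof} applies this to smooth approximations of the level set flow.

\section{Some preliminaries}\label{s:prel}

\subsection{Formal argument}

This subsection is only a guide to the proof. If two sheets move by mean curvature, the logarithm of their distance $d$ is a super-solution of the heat equation. So they can merge only with the help of small necks joining them. A neck that moves quickly uses up part of the finite dissipation in Huisken's monotonicity formula. A neck that moves slowly is close to a minimal hypersurface. If this hypersurface is stable, its highly curved part is too small to matter. If it is unstable, it strongly amplifies every positive solution $\phi$ of the linearized equation. We therefore expect that, at scale $r$ and on average,
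\[
\log(r/d)\lesssim\eta\log\phi\qquad\text{for every }\eta>0 .
\]
Moreover $\log(r/d)$ decreases at a definite rate while the sheets are close. Hence at most $C\eta\log\phi$ dyadic scales should carry several sheets. In a family of level sets, $\phi$ is the spacing between neighbouring levels, and its integral is a volume. For a typical level it grows at most like a power of $1/r$. The scales with several sheets then have density zero.

\subsection{Super-solutions}

In Sections \ref{s:prel}--\ref{s:sep} we fix $n\ge2$ and $E\ge1$. Unless we say otherwise, $c$ and $C$ denote positive constants that depend only on $n$ and $E$. For $x\in\R^{n+1}$ we set
\[
G(x,\sigma)=(4\pi\sigma)^{-n/2}e^{-|x|^2/4\sigma}.
\]

A \emph{smooth flow} $\M$ is a family of complete, properly embedded hypersurfaces $M_t\subset\R^{n+1}$, $-1\le t\le t_*<0$, moving with velocity $\vec H$, which satisfies the entropy bound
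\begin{equation}\label{entropy}
\int_{M_t}G(\cdot-y,\sigma)\le E\qquad\text{for all }y,\ \sigma,\ t .
\end{equation}
We also require that $A$ and its derivatives are bounded and that the $M_t$ have tubular neighborhoods of uniform width. No constant will depend on these last bounds. We identify $\M$ with its space-time track, and we use the same words for translated and rescaled flows.

Let $\Box=\partial_t-\Delta_{M_t}$, where $\partial_t$ follows the normal motion. A \emph{Jacobi field} is a solution of $\Box\phi=|A|^2\phi$ which is bounded, together with its derivatives, and has $\inf\phi>0$. We always write $f=\log\phi$. With $\nu$ the unit normal, direct computations give
\begin{equation}\label{formulas}
\begin{gathered}
\Box x=0,\qquad\Box|x|^2=-2n,\qquad\Box f=|A|^2+|\n f|^2,\\
\Box\, G(x-y,t-t')=\frac{(\nu\cdot(x-y))^2}{4(t-t')^2}\,G(x-y,t-t').
\end{gathered}
\end{equation}
Set $\rho(x,t)=G(x,|t|)$, $V=|\vec H+x^\perp/(2|t|)|$ and $\F(t)=\int_{M_t}\rho$. The monotonicity formula \cite{Hu,EH} reads
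\begin{equation}\label{huisken}
\frac d{dt}\int_{M_t}u\rho=\int_{M_t}(\Box u-V^2u)\rho .
\end{equation}
In particular $\F$ is nonincreasing and $\iint V^2\rho\le E$.

It is convenient to express mean value inequalities by Brownian motion. Given $X=(x,t)\in\M$, let $\B_\sigma=(\bb_\sigma,t-\sigma)$ be the diffusion on $\M$ that starts from $X$ and has generator $-\Box$. It runs backward in time.

\begin{defi}\label{super}
Let $u$ be continuous with polynomial growth, and let $q$ be Borel and bounded below, both defined on $\M\cap\{t\ge t_1\}$. We write $\Box u\ge q$ if
\[
u(X)\ge\E\,u(\B_S)+\E\int_0^Sq(\B_\sigma)\,d\sigma
\]
for all $X=(x,t)$ and all stopping times $S\le t-t_1$.
\end{defi}

By Dynkin's formula, this is the usual inequality when $u$ is smooth. If $q$ is bounded, the solution of $\Box u=q$ with $u(\cdot,t_1)=0$ is continuous. It satisfies the definition with equality, and it satisfies \eqref{huisken} in integrated form. From \eqref{formulas}, and from \eqref{huisken} centered at $X$, we get
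\begin{equation}\label{bm}
\E|\bb_S-x|^2=2n\,\E S,\qquad\text{the density of $\bb_\sigma$ is at most }G(\cdot-x,\sigma).
\end{equation}

\subsection{The separation function}

For $X=(x,t)\in\M$ with $t>-1$, and for a small $\ep_0>0$, define
\[
\rr(X)=\sup\Big\{r<\sqrt{t+1}:\ \int_{M_{t-r^2}}G(\cdot-x,r^2)<1+\ep_0\Big\}.
\]
In view of \eqref{entropy}, White's regularity theorem \cite{W3} has the following standard form.

\begin{lem}\label{white}
There are $\ep_0,c_0\in(0,1)$, depending only on $n$ and $E$, with the following property. Let $X=(x,t)\in\M$ and $r=c_0\rr(X)$. In $B_r(x)\times(t-r^2,t+r^2)$ the flow, where it is defined, is a single graph with slope at most $1/10$ and with scale invariant bounds on all derivatives. At every point of this graph, $\rr\ge r$.
\end{lem}

Fix $\theta_0\in(0,1)$ so small that $\int_{\{|y|\ge1\}}G(y,\theta_0^2)\le\ep_0/2$ for every measure satisfying \eqref{entropy}. The \emph{separation function} is
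\[
\s=\min(d,\,2\rr/\theta_0),\qquad
d(x,t)=\inf\{|y-x|:\ y\in M_t\setminus\{x\},\ y-x\perp T_yM_t\}.
\]
Lemma \ref{white} gives $d\ge c_0\rr$. Hence the infimum is attained when it is finite, and $\s$ is comparable to $\rr$. The functions $\rr$, $d$ and $\s$ are lower semicontinuous. The last assertion of Lemma \ref{white} gives
\begin{equation}\label{lip}
\s(y,t')\le C\big(\s(x,t)+|x-y|+|t-t'|^{1/2}\big).
\end{equation}

Any sequence of smooth flows $\M_j$ has a subsequence that converges, at every time, to an integral Brakke flow \cite{I2}. Limit points of the $\M_j$ lie in its support. Call a point $Y$ of the support \emph{regular} if the limit is a smooth flow of multiplicity one in a backward parabolic neighborhood of $Y$. By Lemma \ref{white}, the convergence is smooth near a regular point, up to the time of that point. If $Y$ is not regular and $Y_j\to Y$, then $\s_j(Y_j)\to0$.

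\subsection{Minimal hypersurfaces}

We use the following known results. All varifolds have codimension one, and a set of negative dimension is empty.

\begin{itemize}
\item[(a)] If the supports of two stationary integral $n$-varifolds in a Riemannian manifold meet in an $\Ha^{n-1}$-null set, then they are disjoint \cite[Theorem 19.1]{Wi}.
\item[(b)] If such a varifold has a stable regular part and an $\Ha^{n-1}$-null singular set, then its singular set has dimension at most $n-7$ \cite[Theorem 18.1]{Wi}.
\item[(c)] Consider two-sided embedded stable minimal hypersurfaces in an open subset of $\R^{n+1}$, with locally bounded areas and singular sets of dimension at most $n-7$. A subsequence converges to a stationary integral varifold whose support is smooth outside a set of dimension at most $n-7$. Near the smooth points the convergence is smooth, possibly with multiplicity \cite{SS}.
\item[(d)] On a two-sided stable minimal hypersurface of $\R^{n+1}$ one has $\int|A|^4\zeta^4\le C\int|\n\zeta|^4$ for all compactly supported Lipschitz functions $\zeta$ \cite{SSY}.
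\item[(e)] Two nonzero integral varifolds that are stationary for $\int e^{-|x|^2/4}$ have intersecting supports \cite[Corollary C.4]{CCMS}.
\end{itemize}

Two kinds of limit flows will occur. In the \emph{static case}, $\mu_t=W$, and we set $\varphi=0$. In the \emph{shrinking case}, $\mu_t=\sqrt{|t|}\,W$; we then set $\varphi=-|x|^2/4$ and use the variables $x/\sqrt{|t|}$ and $-\log|t|$. In both cases $W$ is stationary for $\int e^\varphi$, which is the area in a conformal metric. Brownian motion becomes the diffusion generated by $\LL=\Delta+\n\varphi\cdot\n$. The \emph{regular set} of $W$ consists of the points near which $W$ is a smooth hypersurface of multiplicity one.

\begin{lem}\label{split}
Let $\M_j$ converge to one of these limits for $t_0-2T<t<t_0$, where $t_0=-1$ in the shrinking case. Let $\B$ start from $(x_j,t_0)\in\M_j$, where $x_j$ tends to a point of a component $\Sigma$ of the regular set of $W$. Assume that
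\begin{equation}\label{logbound}
\sup_j\ \sup_{S\le T}\ \E\log_+\big(1/\s_j(\B_S)\big)<\infty .
\end{equation}
Then the $\LL$-diffusion on $\Sigma$ has infinite lifetime, and $\Ha^{n-1}(\Sb\setminus\Sigma)=0$. Moreover $|\Sigma|$ and $W'=W-|\Sigma|$ are stationary and have disjoint supports.
\end{lem}

\begin{proof}
Exhaust $\Sigma$ by smooth relatively compact domains $\Sigma_k$. Stop the Brownian motion of $\M_j$ when it leaves the part lying over $\Sigma_k$. By smooth convergence, it converges in law to the $\LL$-diffusion stopped at its exit time $S_k$ from $\Sigma_k$.

In a fixed ball, $\partial\Sigma_k$ approaches $\Sb\setminus\Sigma$, which contains no regular point. So $\s_j$ tends to zero over this part of $\partial\Sigma_k$ as $j\to\infty$ and then $k\to\infty$. By \eqref{logbound}, the probability of leaving through it before time $T$ tends to zero. By \eqref{bm}, the probability of leaving a large ball is small. Thus the $\LL$-diffusion from $\lim x_j$ almost surely survives for a fixed positive time. By the strong maximum principle and the Markov property, its lifetime is infinite from every starting point.

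Let $v_k(x)=\E_x\,e^{-S_k}$. Then $v_k=1$ outside $\Sigma_k$, $\LL v_k=v_k$ in $\Sigma_k$, and $v_k\downarrow0$ on $\Sigma$. For $\zeta\in C_c^\infty(\R^{n+1})$, testing the equation with $(1-v_k)\zeta^2$ gives
\[
\int_\Sigma|\n v_k|^2\zeta^2e^\varphi=\int_\Sigma(1-v_k)\big(v_k\zeta^2+2\zeta\,\n\zeta\cdot\n v_k\big)e^\varphi .
\]
Hence $\n v_k$ is bounded in $L^2$ on bounded sets. By interior estimates it tends to zero pointwise, and therefore in $L^1$ on bounded sets. The identity then shows that it tends to zero in $L^2$ on bounded sets. Using $1-v_k$ as a cut-off function, we see that $|\Sigma|$ is stationary. So is $W'$.

Let $x$ range over a bounded part of $\Sb\setminus\Sigma$. We have $v_k=1$ near $x$, and the density of $|\Sigma|$ at $x$ is at least one. The mean value inequality \cite[\S18]{Si} gives
\[
1\le C\int_{\Sigma\cap B_1(x)}v_k+C\int_0^1r^{-n}\int_{\Sigma\cap B_r(x)}|\n v_k|\,dr,
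\]
where $C$ may depend on the bounded part. The first term tends to zero uniformly. So, for large $k$, each $x$ has a radius $r\le1$ with $\int_{\Sigma\cap B_r(x)}|\n v_k|\ge cr^{n-1/2}$. By the Cauchy--Schwarz inequality, $\int_{\Sigma\cap B_r(x)}|\n v_k|^2\ge cr^{n-1}$. Vitali's covering lemma and the limit $k\to\infty$ now give $\Ha^{n-1}(\Sb\setminus\Sigma)=0$. Since $\spt W'$ does not meet $\Sigma$, the last assertion follows from (a).
\end{proof}

The next lemma turns slow growth of a Jacobi field into a stability inequality.

\begin{lem}\label{growth}
Let $\phi>0$ solve $\phi_\tau=\LL\phi+|A|^2\phi$ on $\Sigma\times(-\infty,0)$, with $\Sigma$ connected. Suppose that $\max_\Omega\phi(\cdot,-T)\ge e^{-\omega T-o(T)}$ as $T\to\infty$, for some compact set $\Omega\subset\Sigma$. Then
\[
\int_\Sigma(|A|^2-\omega)\zeta^2e^\varphi\le\int_\Sigma|\n\zeta|^2e^\varphi\qquad\text{for all }\zeta\in C_c^\infty(\Sigma).
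\]
\end{lem}

\begin{proof}
Let $w\ge0$ be the first Dirichlet eigenfunction of a smooth relatively compact domain, with $(\LL+|A|^2)w=\lambda w$. Then $\frac d{d\tau}\int\phi we^\varphi\ge\lambda\int\phi we^\varphi$, so this integral is $O(e^{-\lambda T})$ at time $-T$. By Harnack's inequality, so is $\max_\Omega\phi(\cdot,-T-1)$. Hence $\lambda\le\omega$.
\end{proof}

Finally we need three estimates for stable hypersurfaces. They matter only when $n\ge7$. For a point $x$ of a hypersurface, let $U(x,r)$ be the connected component containing $x$ of its intersection with the open ball $B_r(x)$. Set $\psi(z)=\min(z,z^3)$.

\begin{lem}\label{stable}
There are $c_1,C_1>0$, depending only on $n$ and $E$, with the following property. Let $\Sigma\subset\R^{n+1}$ be a connected, embedded, two-sided stable minimal hypersurface that satisfies \eqref{entropy}, with $\dim(\Sb\setminus\Sigma)\le n-7$.
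\begin{itemize}
\item[(i)] $\int_{\Sigma\cap B_{4r}(x)}|A|^4\le C_1r^{n-4}$ for all $x$ and $r$.
\item[(ii)] If $x\in\Sigma$ and $r|A(x)|\ge1$, then $\int_{U(x,r)}\psi(r|A|)\ge c_1r^n$.
\item[(iii)] If $\Sigma$ is not flat and $p_\sigma\le G(\cdot,\sigma)$ are probability densities on $\Sigma$, then
\[
\liminf_{\sigma\to\infty}\ \sigma\int_\Sigma|A|^2p_\sigma\ge c_1 .
\]
\end{itemize}
\end{lem}

\begin{proof}
(i) This follows from (d). Since $\Ha^{n-4}(\Sb\setminus\Sigma)=0$, the singular set can be cut off at an arbitrarily small cost in $\int|\n\zeta|^4$.

(ii) Take $x=0$ and $r=1$, and suppose that the integrals tend to zero along a sequence. By (c), the sets $U(0,1)$ converge in $B_1$ to a limit whose smooth part is flat. Its singular set is too small to disconnect a hyperplane, or to contain the intersection of two hyperplanes. So the limit consists of disjoint flat discs, and the convergence is smooth. This contradicts $|A(0)|\ge1$.

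(iii) Suppose that the lower limit is less than $1/i$ for some $\Sigma_i$. Choose $\sigma_i$ with $\sigma_i\int|A|^2p_{\sigma_i}<1/i$. We take it so large that $\Sigma_i/\sqrt{\sigma_i}$ is within $1/i$ of a cone, as a varifold, and has a point in $B_{1/i}$ where $|A|\ge i$. By (c), these hypersurfaces converge to a cone whose support is singular at the origin. The rescaled probability measures converge to a probability measure with bounded density on the cone, and $A=0$ almost everywhere for this measure. By analyticity, a component of the smooth part is flat. So the cone contains a hyperplane through the origin. The rest of the cone is a stationary cone which meets this hyperplane in an $\Ha^{n-1}$-null set. By (a), it is zero. Then the origin is not singular, a contradiction.
\end{proof}

\section{A comparison principle}\label{s:comp}

We now show that $\log(1/\s)$ behaves like a sub-solution, up to three source terms. They correspond to the unstable, fast and stable necks of the formal argument.

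Fix a smooth flow, a Jacobi field $\phi$, a time $t_1\in(-1,t_*)$, and numbers $K\ge1$, $\Lambda\in\R$ and $\vartheta\in(0,1+t_1)$. The natural length scale of the weight $\rho$ is
\[
\ell(x,t)=\frac{|t|}{\sqrt{4n|t|+|x|^2}} .
\]
Fast necks are detected by
\[
Q(x,t)=\int_{-1}^{t-\vartheta}\int_{M_{t'}}\frac{(\nu(x,t)\cdot(x-y))^2}{4(t-t')^2}\,G(x-y,t-t')\,V^2(y,t')\,d\Ha^n(y)\,dt' .
\]
Stable necks are detected by a Borel set $\D\subset\M$, defined as follows. At a point where $A(x,t)\ne0$, let $\lambda$ be the largest number of the form $2^k$, $k\in\mathbb Z$, with $\lambda\le|A(x,t)|$, and let $r=K/\lambda$. The point belongs to $\D$ if $r\le\ell(x,t)$ and, on $M_t$,
\begin{equation}\label{deep}
\lambda^2\,\Ha^n\big(U(x,3r)\cap\{|A|\ge\lambda\}\big)\le\frac1{Kr^2}\int_{U(x,r)\cap\{f\le\Lambda\}}\psi(r|A|).
\end{equation}

\begin{prop}\label{key}
For each $\eta\in(0,1)$ there are $K,R\ge1$, depending only on $n$, $E$ and $\eta$, with the following property. Let $\D'=\D\cup\{f\ge\Lambda-R\}$. Suppose that, for $t_1\le t\le t_*$ and some constant $\ep'>0$,
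\begin{equation}\label{source}
\Box\Pi\ge\eta\,\Box f+RQ+\eta K|A|^2\mathbf 1_{\D'}+\ep' .
\end{equation}
Suppose that $\log\s+\Pi$ attains its minimum at $X=(x,t)$, and that $\vartheta\le\s(X)^2/R$. Then
\[
R\,\s(X)\ge\min\big(\ell(X),\sqrt{t-t_1}\,\big).
\]
\end{prop}

The proof occupies the rest of this section. We fix
\begin{equation}\label{choiceK}
K>\max\big(1,\ C_1/c_1,\ 1/(\eta c_1)\big),
\end{equation}
and suppose that there are counterexamples $\M_j,\phi_j,\Lambda_j,\vartheta_j,\Pi_j,X_j$ with $R_j\to\infty$.

\subsection{The limit flow}

Translate and rescale so that $X_j$ is the space-time origin and $\s_j(0)=1$. The objects $V$, $\ell$, $Q$, $\D$ and $\Pi$ are carried along, and \eqref{source} keeps its form. The functions $\Pi_j$ are now defined at least for $-R_j^2\le t\le0$, and $\vartheta_j\to0$.

Before rescaling we have $|x|/|t|\le1/\ell$, and $\ell\ge c\,\ell(X)$ in the backward parabolic ball of radius $\ell(X)$ about $X$. Therefore, after rescaling,
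\[
\ell_j\to\infty,\qquad V_j-|\vec H_j|\to0\qquad\text{locally uniformly in }\{t\le0\}.
\]

Let $\B$ start from the origin, and let $S\le T$ be a stopping time. By minimality, $\Pi_j(0)-\Pi_j(\B_S)\le\log\s_j(\B_S)$. Definition \ref{super}, \eqref{lip} and \eqref{bm} give, for large $j$,
\begin{equation}\label{mainineq}
\begin{split}
\E\int_0^S\big(\eta\,\Box f_j+R_jQ_j+\eta K|A|^2\mathbf 1_{\D_j'}\big)(\B_\sigma)\,d\sigma
&\le\E\log\s_j(\B_S)\\
&\le\E\log_+\s_j(\B_S)\le\tfrac12\log(1+T)+C .
\end{split}
\end{equation}
The three terms on the left are nonnegative. In particular
\begin{equation}\label{logs}
\E\log\s_j(\B_S)\ge0,\qquad\E\log_+\big(1/\s_j(\B_S)\big)\le\tfrac12\log(1+T)+C .
\end{equation}

Pass to a subsequence so that $\M_j$ converges to an integral Brakke flow $(\mu_t)_{t\le0}$, and so that $V_j^2\,d\Ha^n dt$ converges to a Radon measure $\mathfrak d$ on $\{t<0\}$. Since $\s_j(0)=1$, the convergence is smooth, with a single sheet, in a backward neighborhood of the origin. Let $P$ be the intersection of the affine tangent hyperplanes of this limit sheet at time $0$.

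We claim that $\mathfrak d$ is supported in $P\times(-\infty,0)$. Suppose that $(y',t')\in\spt\mathfrak d$ and that $y'$ is not in the tangent hyperplane at some point $y$ of the sheet. Then $Q_j$ has a positive lower bound, independent of $j$, in a fixed backward neighborhood of $(y,0)$. The expected time that $\B$ spends in this neighborhood is also bounded below. Since $R_j\to\infty$, this contradicts \eqref{mainineq}.

Consequently, outside $P$, the measure $\mu_t$ is independent of $t<0$ and has zero mean curvature. There are two cases.

If $P$ is not a hyperplane, it has $\mu_t$-measure zero. Then $\mu_t=W$ for all $t<0$, where $W$ is a stationary integral varifold. We set $t^\sharp=-\infty$.

Suppose that $P$ is a hyperplane. The mean curvature of an integral varifold with locally bounded first variation agrees almost everywhere, on any $C^2$ hypersurface, with the mean curvature of that hypersurface \cite{Me}. So it also vanishes almost everywhere on $P$. Hence $\mu_t$ is stationary for almost every $t$, and it is nonincreasing in $t$. By the constancy theorem, the difference of two such slices is an integer multiple of $|P|$. Thus there are a stationary integral varifold $W$ and a time $t^\sharp\in[-\infty,0)$ with
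\begin{equation}\label{sharp}
\mu_t=W\quad\text{for }t^\sharp<t<0,\qquad\mu_t\ge W+|P|\quad\text{for }t<t^\sharp .
\end{equation}

In both cases the origin belongs to the regular set of $W$. Let $\Sigma$ be its component. It is two-sided, being a smooth limit of multiplicity one of two-sided hypersurfaces. By \eqref{logs} and Lemma \ref{split},
\begin{equation}\label{decomp}
W=|\Sigma|+W',\qquad\Sb\cap\spt W'=\emptyset,\qquad\Ha^{n-1}(\Sb\setminus\Sigma)=0 .
\end{equation}
Moreover the heat kernel $p_\sigma=p_\sigma(0,\cdot)$ of $\Sigma$ has mass one. By \eqref{bm}, $p_\sigma\le G(\cdot,\sigma)$.

\subsection{The limit sheet is flat}

Suppose that $\Sigma$ is not flat. By analyticity $P$ is not a hyperplane, so $t^\sharp=-\infty$. In this subsection $C$ may also depend on $\eta$.

\vskip6pt\noindent{\bf Stability of $\Sigma$.}
Let $\hat\phi_j=\phi_j/\phi_j(0)$ and $\hat f_j=\log\hat\phi_j$. Fix $T\ge1$. By \eqref{mainineq}, $\E\hat f_j(\B_{2T})\ge-C\log(2+T)$. Since $\Box\hat\phi_j\ge0$, we also have $\E(\hat f_j)_+(\B_{2T})\le\E\hat\phi_j(\B_{2T})\le1$. Hence
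\begin{equation}\label{two1}
\E\,(\hat f_j)_-(\B_{2T})\le C\log(2+T).
\end{equation}
Let $\B'$ start from points $Y_j\in\M_j$, at time $-T$, which tend to $(0,-T)$. Then
\begin{equation}\label{two2}
\E\,\hat\phi_j(\B'_T)\le\hat\phi_j(Y_j).
\end{equation}
Both $\B_{2T}$ and $\B'_T$ lie in the slice $t=-2T$, and their laws approach $p_{2T}$ and $p_T$. These two densities overlap. Indeed, both are at most $(4\pi T)^{-n/2}$, so the symmetry of the heat kernel gives
\[
\int_\Sigma\min(p_T,p_{2T})\ge(4\pi T)^{n/2}\int_\Sigma p_Tp_{2T}=(4\pi T)^{n/2}\int_\Sigma p_{3T/2}^2\ge c .
\]
The last step holds because half of the mass of $p_{3T/2}$ lies in $\Sigma\cap B_{C\sqrt T}$, whose area is at most $CT^{n/2}$.

The Dirichlet heat kernels over relatively compact domains of $\Sigma$ converge. So, for large $j$, the laws of $\B_{2T}$ and $\B'_T$ dominate a common measure of mass $c/2$. Markov's inequality in \eqref{two1} and \eqref{two2} then provides one point at which $(2+T)^{-C}\le\hat\phi_j\le C\hat\phi_j(Y_j)$. Therefore
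\[
\hat\phi_j(Y_j)\ge(2+T)^{-C}.
\]

By this bound and Harnack's inequality, $\hat f_j$ is locally bounded on $\Sigma\times(-\infty,0)$. A subsequence of $\hat\phi_j$ converges there to a positive solution, which satisfies the hypothesis of Lemma \ref{growth} with $\omega=0$. So $\Sigma$ is stable. By \eqref{decomp} and (b), $\dim(\Sb\setminus\Sigma)\le n-7$, and Lemma \ref{stable} applies.

\vskip6pt\noindent{\bf The curved points of $\Sigma$ lie in $\D'_j$.}
Fix $t<0$ and $x\in\Sigma$ with $A(x)\ne0$, and let $(x_j,t)\in\M_j$ tend to $(x,t)$. We claim that $(x_j,t)\in\D'_j$ for large $j$. It suffices to argue along subsequences.

If $f_j(0)\ge\Lambda_j-R_j/2$, the claim holds because $\hat f_j$ is locally bounded. In the opposite case, for the same reason, $f_j\le\Lambda_j$ at time $t$ over any compact subset of $\Sigma$, once $j$ is large. We may assume that the numbers $\lambda_j$ and $r_j$ attached to $(x_j,t)$ converge to $\lambda$ and $r=K/\lambda$. Since $r|A(x)|\ge1$, Lemma \ref{stable}(ii) shows that the right-hand side of \eqref{deep} has lower limit at least $c_1K^{-1}r^{n-2}$.

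The sets $U(x_j,3r_j)$ are connected, so by \eqref{decomp} they accumulate only on $\Sb$. Their area near $\Sb\setminus\Sigma$ is arbitrarily small, and elsewhere the convergence is smooth. By Lemma \ref{stable}(i), the left-hand side of \eqref{deep} has upper limit at most
\[
C_1\lambda^{-2}r^{n-4}=C_1K^{-2}r^{n-2}.
\]
Since $K>C_1/c_1$ and $\ell_j\to\infty$, the claim follows.

Fatou's lemma in \eqref{mainineq} now gives, for every $T$,
\[
\eta K\int_0^T\int_\Sigma|A|^2p_\sigma\,d\sigma\le\tfrac12\log(1+T)+C .
\]
By Lemma \ref{stable}(iii) this implies $\eta Kc_1\le1/2$, contrary to \eqref{choiceK}. Hence $\Sigma$ is flat.

\subsection{Completion of the proof of Proposition \ref{key}}

Now $P$ is a hyperplane. By the constancy theorem and \eqref{decomp}, $\Sigma=P$. Let $D\in(0,\infty]$ be the distance from the origin to $\spt W'$.

\vskip6pt\noindent{\bf We have $t^\sharp=-\infty$.}
Suppose not, and let $D'=\min(D,1)/2$. Choose $0<T'<|t^\sharp|<T$ with $T-T'$ small. Up to time $T'$, the process $\bb$ converges to Brownian motion on $P$. So $|\bb_{T'}|\le D'/2$ with probability bounded below. By \eqref{bm} and the Markov property, $|\bb_T|\le D'$ with probability bounded below. By \eqref{sharp}, no point of $\overline B_{D'}\times\{-T\}$ is regular, so $\s_j\to0$ uniformly there. This contradicts \eqref{logs}.

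\vskip6pt\noindent{\bf We have $d_j(0)=1$ for large $j$.}
Near compact subsets of $P\times(-\infty,0]$, the flow $\M_j$ is a single sheet that converges smoothly to $P$. For a point $x$ on this sheet, a nearest point on the rest of the hypersurface is admissible in the definition of $d_j(x,t)$. Hence
\begin{equation}\label{nearest}
d_j(x,t)\le|x-y|
\end{equation}
whenever $(x,t)$ is on the sheet, $(y,t)\in\M_j$ is off the sheet, both lie in a fixed bounded set, and $j$ is large.

If $D<\infty$, it follows that $\limsup\s_j\le D+|x|$ over each point $(x,t)\in P\times(-\infty,0)$. By \eqref{logs} and \eqref{lip} we get $\E\log(D+|\bb_T|)\ge0$ for Brownian motion on $P$. Letting $T\to0$, we obtain $D\ge1$.

So $D\ge1$ in all cases, and the integral of $G(\cdot,\theta_0^2)$ against $W$ is at most $1+\ep_0/2$. For large $j$ this gives $2\rr_j(0)/\theta_0\ge2$. Since $\s_j(0)=1$, we conclude that $d_j(0)=1$.

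\vskip6pt\noindent{\bf The two sheets cannot approach each other.}
Fix a large $j$. There is a point $y_0$ of the hypersurface at time $0$ with $|y_0|=1$, at which $y_0$ is a normal vector. It cannot lie on the nearly flat sheet through the origin. Choose orthonormal bases $(e_i)$ and $(e'_i)$ of the tangent spaces at $0$ and $y_0$ such that
\[
e_1=\cos\theta\,e'_1+\sin\theta\,y_0,\qquad e_i=e'_i\quad(i\ge2),\qquad0\le\theta\le\pi/2 .
\]
Match points near $0$ with points near $y_0$ through the corresponding normal coordinates at time $0$, and let both follow the normal motion. This defines a smooth map $y=y(x,t)$ near the origin of $\M_j$.

At the origin we have $\Box(x-y)=0$ and $\n_i(x-y)=e_i-e'_i$. So $h=\log|x-y|$ satisfies
\[
\Box h(0)=2\big((e_1-e'_1)\cdot y_0\big)^2-|e_1-e'_1|^2=2\cos\theta\,(1-\cos\theta)\ge0 .
\]
By \eqref{nearest}, $h\ge\log\s_j$ near the origin, with equality at the origin. Thus $h+\Pi_j$ has a local minimum there. But by \eqref{source}, $\Box(h+\Pi_j)$ has a positive lower bound in a small backward neighborhood of the origin. Definition \ref{super}, applied with the exit time from this neighborhood, gives a contradiction. This proves Proposition \ref{key}.\qed

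\section{Separation of layers}\label{s:sep}

In this section we assume that a Jacobi field grows at most polynomially, and we show that $\s$ is comparable to the parabolic scale most of the time. Let $t_*=-e^{-L}$ and $-1<t_1<t_2<t_*$. Our hypotheses, with positive constants $a$ and $\omega$, are
\begin{gather}
\s(x,t)\ge e^{-a(1+|x|^2)}\qquad\text{for }t_1\le t\le t_2,\label{H1}\\
\phi\ge1,\qquad\int_{M_{t_*}}\phi\,\rho\le e^{\omega L}.\label{H2}
\end{gather}

\begin{thm}\label{sep}
Let $\eta\in(0,1)$. There are $\delta,C_\eta>0$, depending only on $n,E,a,t_1,t_2,\eta$, with the following property. If \eqref{H1} and \eqref{H2} hold, there is a continuous function $Z\ge0$ on $\M\cap\{t\ge t_1\}$ such that
\begin{equation}\label{Z1}
\s\ge\delta\,\ell\,e^{-Z},\qquad\Box Z\ge\eta\,\Box f-\frac1{8|t|},
\end{equation}
and
\begin{equation}\label{Z2}
\int_{t_1}^{t_*}\int_{M_t\cap\{Z\ge1\}}\rho\ \frac{dt}{|t|}\le C\eta\,\omega L+C_\eta+\int_{-1}^{t_*}\big(\F(t)-\F(t_*)\big)\frac{dt}{|t|}.
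\end{equation}
\end{thm}

\subsection{Construction of a super-solution}

Take $K$ and $R$ from Proposition \ref{key}. Set $\Lambda=\omega L+R$, and choose $\vartheta<1+t_1$ with $0<\vartheta\le\inf_{t\ge t_1}\s^2/R$. We first check that $\D$ carries little curvature.

\begin{lem}\label{small}
We have $\displaystyle\iint_\D|A|^2\rho\le C(\Lambda+1)/K$.
\end{lem}

\begin{proof}
Fix $t$ and $\lambda=2^k$, and let $r=K/\lambda$. Let $\D_\lambda$ be the set of $x$ with $(x,t)\in\D$ and $\lambda\le|A(x,t)|<2\lambda$. Choose a maximal family of points $x_i\in\D_\lambda$ such that the sets $U(x_i,r)$ are disjoint. Then the sets $U(x_i,3r)$ cover $\D_\lambda$. Since $r\le\ell(x_i,t)$, the values of $\rho$ on $B_{3r}(x_i)$ are comparable. So \eqref{deep} gives
\[
\int_{\D_\lambda}|A|^2\rho\le\frac CK\int_{M_t\cap\{f\le\Lambda\}}r^{-2}\psi(r|A|)\,\rho .
\]
We have $\sum_\lambda r^{-2}\psi(r|A|)\le4|A|^2$. It remains to bound $\iint_{\{f\le\Lambda\}}|A|^2\rho$.

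Let $\xi$ be smooth, concave and nondecreasing, with $\xi(z)=z$ for $z\le\Lambda$ and $\xi\le\Lambda+1$. Then $\xi(f)\ge0$ and $\Box\,\xi(f)\ge|A|^2\mathbf 1_{\{f\le\Lambda\}}$. By \eqref{huisken},
\[
\iint_{\{f\le\Lambda\}}|A|^2\rho\le\int_{M_{t_*}}\xi(f)\rho+\iint\xi(f)V^2\rho\le2E(\Lambda+1).\qedhere
\]
\end{proof}

Let $\Pi_2$ solve $\Box\Pi_2=|A|^2\mathbf 1_\D$ with $\Pi_2(\cdot,t_1)=0$, and let
\[
\Pi_1(x,t)=\int_{-1}^{t-\vartheta}\int_{M_{t'}}G(x-y,t-t')\,V^2(y,t')\,d\Ha^n(y)\,dt' .
\]
This function is smooth. By \eqref{formulas} it satisfies $\Box\Pi_1\ge Q$, since the upper limit of integration contributes a nonnegative term. Define
\[
\Pi_0=\eta f+R\,\Pi_1+\eta K\,\Pi_2+\eta Ke^{-\omega L}\phi+a\big(1+|x|^2+2n(t+1)\big)+\log\frac1{|t_2|}.
\]
Every term is nonnegative. Since $e^{-\omega L}\phi\ge1$ on $\{f\ge\Lambda-R\}$, we have
\begin{equation}\label{Pi0}
\Box\Pi_0\ge\eta\,\Box f+RQ+\eta K|A|^2\mathbf 1_{\D'} .
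\end{equation}

\begin{lem}\label{mass}
We have $\displaystyle\int_{M_{t_*}}\Pi_0\,\rho\le C\eta\,\omega L+C_\eta$.
\end{lem}

\begin{proof}
By \eqref{H2} and the inequality $f\le\omega L+e^{-\omega L}\phi$, we have $\int f\rho\le E\omega L+1$ and $\int e^{-\omega L}\phi\rho\le1$. Next, for $\sigma,\sigma'>0$,
\[
G(x-y,\sigma)\,G(x,\sigma')=G(y,\sigma+\sigma')\,G\Big(x-\frac{\sigma'y}{\sigma+\sigma'},\frac{\sigma\sigma'}{\sigma+\sigma'}\Big).
\]
With $\sigma=t_*-t'$ and $\sigma'=|t_*|$, this and \eqref{entropy} give $\int\Pi_1\rho\le E\iint V^2\rho\le E^2$. By \eqref{huisken} and Lemma \ref{small}, $\eta K\int\Pi_2\rho\le C\eta(\omega L+R+1)$. The last two terms of $\Pi_0$ contribute at most $C_\eta$.
\end{proof}

We now subtract the gain that comes from the shrinking of the scale. By Picard iteration there is a bounded continuous solution $\Psi$ of
\[
\Box\Psi=\frac{\min\big((\Pi_0-\Psi)_+,1\big)}{8|t|},\qquad\Psi(\cdot,t_1)=0 .
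\]
It satisfies $0\le\Psi\le\frac18\log(1/|t|)$. We set
\[
Z=\Pi_0-\Psi .
\]

\subsection{Proof of Theorem \ref{sep}}

We have $Z\ge0$ at time $t_1$, and $\Box Z\ge-\min(Z_+,1)/(8|t|)$. Stopping $\B$ at the first time when $Z\ge0$, we find that $Z\ge0$ everywhere. The second inequality in \eqref{Z1} follows from \eqref{Pi0}.

Let $w=4n|t|+|x|^2$. Then $\Box w=-6n$, and so
\[
\Box\log\ell=-\frac1{|t|}-\frac{\Box w}{2w}-\frac{|\n w|^2}{2w^2}\le-\frac1{|t|}+\frac{3n}{w}\le-\frac1{4|t|}.
\]
Hence $\Pi=Z-\log\ell$ satisfies \eqref{source} with $\ep'=1/8$.

Set $\delta=\sqrt{t_2-t_1}/R$. The function $\log\s+\Pi$ is lower semicontinuous and tends to $+\infty$ as $|x|\to\infty$. So it attains its minimum at some $X=(x,t)$. Suppose that this minimum is less than $\log\delta$. By \eqref{H1} and the last two terms of $\Pi_0$, the function is nonnegative for times up to $t_2$. Hence $t>t_2$. Since $Z\ge0$ and $\ell\le1$, we get
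\[
R\,\s(X)<\sqrt{t_2-t_1}\ \ell(X)\le\min\big(\ell(X),\sqrt{t-t_1}\,\big).
\]
This contradicts Proposition \ref{key}, and proves the first inequality in \eqref{Z1}.

Finally we apply \eqref{huisken} to $\Psi$. Since $\Psi\le\Pi_0$ and $\Psi\le\frac18\log(1/|t|)$,
\[
\frac18\int_{t_1}^{t_*}\int_{M_t\cap\{Z\ge1\}}\rho\ \frac{dt}{|t|}\le\int_{M_{t_*}}\Pi_0\,\rho-\frac18\int_{-1}^{t_*}\F'(t)\log\frac1{|t|}\,dt .
\]
Lemma \ref{mass} and an integration by parts give \eqref{Z2}.\qed

\subsection{Limits at the separated scales}

One point at which $Z$ is small is enough to control a whole tangent flow.

\begin{lem}\label{shrinker}
Let $\M_i$ and $Z_i$ be as in Theorem \ref{sep}, with the same $E,a,t_1,t_2,\eta$. Let $X_i=(x_i,-r_i^2)\in\M_i$ satisfy $r_i\to0$, $\sup|x_i|/r_i<\infty$ and $Z_i(X_i)\le1$. Suppose that the flows $\M_i$, dilated by $1/r_i$, converge for $t<-1$ to $\sqrt{|t|}\,W$. Then $W=|\Sigma|$ for a regular shrinker $\Sigma\subset\R^{n+1}$.
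\end{lem}

\begin{proof}
In this proof constants may depend on the sequence. The inequalities \eqref{Z1} are invariant under the dilation. So we may assume that $X_i=(x_i,-1)$ with $x_i\to x_\infty$. Then $\s_i(X_i)\ge c$, and $x_\infty$ lies in a component $\Sigma$ of the regular set of $W$.

Let $\B$ start from $X_i$. For $S\le e^T-1$ and large $i$, \eqref{Z1} gives
\begin{equation}\label{ZB}
\E\,Z_i(\B_S)+\eta\,\E\int_0^S\Box f_i(\B_\sigma)\,d\sigma\le1+T/8 .
\end{equation}
Since $\log(1/\s_i)\le Z_i+\log(1/(\delta\ell))$, condition \eqref{logbound} holds. By Lemma \ref{split}, $W=|\Sigma|+W'$, where the two summands are stationary and have disjoint supports, and $\Ha^{n-1}(\Sb\setminus\Sigma)=0$. By (e), $W'=0$. Thus $W$ has multiplicity one.

It remains to estimate the singular set. Let $T\ge1$ and $\sigma=e^T-1$. By Lemma \ref{split} and \eqref{bm}, the limit law of $e^{-T/2}\bb_\sigma$ is a probability measure on $\Sigma$ with density at most $Ce^{-|x|^2/8}$. So there is a compact set $\Omega\subset\Sigma$, independent of $T$, over which $\B_\sigma$ lies with probability at least $1/2$ for large $i$.

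Let $\hat\phi_i=\phi_i/\phi_i(X_i)$. As in \eqref{two1}, the bound \eqref{ZB} gives $\E(\log\hat\phi_i)_-(\B_\sigma)\le C(1+T)$. Hence $\hat\phi_i\ge e^{-C(1+T)}$ at some point over $\Omega$ at time $-e^T$. By Harnack's inequality, a subsequence of $\hat\phi_i$ converges to a positive solution on $\Sigma\times(-\infty,0)$, in the variables of the shrinking case. Lemma \ref{growth} then gives a constant $\omega'\ge0$ such that
\[
\int_\Sigma(|A|^2-\omega')\zeta^2e^{-|x|^2/4}\le\int_\Sigma|\n\zeta|^2e^{-|x|^2/4}\qquad\text{for all }\zeta\in C_c^\infty(\Sigma).
\]

We turn this into true stability by adding a variable $z$. Choose $k$ with $k^2/4=\omega'+1/2$. The two-sided hypersurface $\Sigma\times\R\subset\R^{n+2}$ is stationary for the weight $e^{-|x|^2/4+kz}$, and its second variation is
\[
\int_{\Sigma\times\R}\Big(|\n_x\zeta|^2+\zeta_z^2-\big(|A|^2+\tfrac12\big)\zeta^2\Big)e^{-|x|^2/4+kz}.
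\]
This is nonnegative, because $\int_\R\zeta_z^2e^{kz}\ge\frac{k^2}4\int_\R\zeta^2e^{kz}$. The singular set $(\Sb\setminus\Sigma)\times\R$ is $\Ha^n$-null. By (b), applied in the corresponding conformal metric, it has dimension at most $n-6$. Hence $\dim(\Sb\setminus\Sigma)\le n-7$.
\end{proof}

\section{Proof of the main results}\label{s:proof}

We first combine the results of Section \ref{s:sep} into a criterion.

\begin{lem}\label{criterion}
Let $(\mu_t)_{-1\le t<0}$ be an integral Brakke flow in $\R^{n+1}$ with bounded area ratios, which reaches the space-time origin. Suppose that for each large integer $L$ there is a smooth flow $\M_L$ with final time $t_*=-e^{-L'}$, where $L\le L'\le L+1$. Assume that \eqref{entropy}, \eqref{H1} and \eqref{H2} hold for $\M_L$, with $L'$ in place of $L$ and with constants independent of $L$. Assume also the following.
\begin{itemize}
\item[(i)] $\F(t_*)\ge1/2$, and $\int_{-1}^{t_*}(\F(t)-\F(t_*))\,|t|^{-1}dt=o(L)$.
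\item[(ii)] If $\tau_i\to\infty$ and $L_i\ge\tau_i$, then $\mu^{\tau_i}$ and the dilations of $\M_{L_i}$ by $e^{\tau_i/2}$ have the same limits in $\{t<-1\}$.
\end{itemize}
Then the origin is a simple point of $\mu$.
\end{lem}

\begin{proof}
Fix $\eta$, and let $Z_L$ be the function given by Theorem \ref{sep}. By \eqref{entropy}, there is $C_2$ such that the region $|x|\ge C_2\sqrt{|t|}$ contributes at most $1/4$ to $\F(t)$. Let $\T_L$ be the set of $\tau<L$ such that, at time $t=-e^{-\tau}>t_1$, the flow $\M_L$ has a point with $|x|<C_2\sqrt{|t|}$ and $Z_L<1$.

At the other times in $(t_1,-e^{-L})$, the inner integral on the left of \eqref{Z2} is at least $1/4$. Hence
\[
|[0,L]\setminus\T_L|\le4C\eta\,\omega L+o(L).
\]
So $\T=\bigcup_L\T_L$ has lower density at least $1-4C\eta\omega$, and $\eta$ is arbitrary. By (ii) and Lemma \ref{shrinker}, every tangent flow along $\T$ is a regular shrinker of multiplicity one.
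\end{proof}

\subsection{Proof of Theorem \ref{main}}

The critical values of a $C^\infty$ function form a set of Hausdorff dimension zero \cite[3.4.3]{Fe}. The regular values of $u_0$ form an open set. It therefore suffices to treat the levels in a compact interval $I$ of regular values.

Choose a smooth nondecreasing function $\Phi$ which is the identity near $I$. We require that $\Phi'$ is supported in a compact interval of regular values, and is first nondecreasing and then nonincreasing. We replace $u_0$ by $g_0=\Phi(u_0)$. This does not change $\Gamma^s$ for $s\in I$, and we still write $g$ for the solution. From now on, constants may depend on $g_0$.

\vskip6pt\noindent{\bf Approximation by graphs.}
For $\ep\in(0,1)$, let $g^\ep$ solve
\[
g^\ep_t=\sqrt{\ep^2+|\n g^\ep|^2}\ H^\ep,\qquad H^\ep=\n\cdot\frac{\n g^\ep}{\sqrt{\ep^2+|\n g^\ep|^2}},\qquad g^\ep(\cdot,0)=g_0 .
\]
By \cite[Section 4]{ES1}, $g^\ep$ is smooth, $|\n g^\ep|\le\max|\n g_0|$, and $g^\ep\to g$ locally uniformly. The graphs
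\[
M^{\ep,s}_t=\{(x,z)\in\R^N\times\R:\ z=(g^\ep(x,t)-s)/\ep\}
\]
move by mean curvature. For fixed $\ep$ they have bounded geometry \cite{EH}. We shall use the previous sections with $n=N$. By the coarea formula, the area of $M^{\ep,s}_0$ in any ball of radius $r$ is at most $Cr^N$. So \eqref{entropy} holds with $E$ independent of $\ep$ and $s$.

The vertical component $\nu_z$ of the upward normal is a Jacobi field. For a large constant $C_0\ge1$ we set
\[
\phi=\frac{C_0\,\nu_z}\ep=\frac{C_0}{\sqrt{\ep^2+|\n g^\ep|^2}}\ge1 .
\]
Note that $\phi\,d\Ha^N=C_0\,\ep^{-1}dx$.

We next verify \eqref{H1}, for $s$ near $I$ and small $\ep$. In the region $|z|\le2c/\ep$ the initial graphs are uniformly smooth and embedded. So $\s\ge c\sqrt t$ for $|z|\le c/\ep$ and small $t$. To handle the remaining region, note that $|A|\le C\phi$ initially. This bound is preserved by the maximum principle \cite{EH}. Hence $|A|\le C/\ep$ and $|D^2(g^\ep/\ep)|\le C\ep^{-4}$, which gives $\s\ge c\min(\ep^4,\sqrt t)$ everywhere. For each small $t_3>0$ we therefore have
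\begin{equation}\label{initial}
\s\ge c(t_3)\,(1+|z|)^{-4}\qquad\text{for }t_3/2\le t\le t_3 .
\end{equation}

We also use the estimate of Evans and Spruck \cite[Theorem 2.2]{ES4}, see also \cite[Section 3]{UL}: if $\int|H^\ep|\,dx$ is bounded uniformly in $\ep$ at $t=0$, then it is bounded uniformly in $\ep$ and $t$. To check the hypothesis, let $h_\ep(p)=p/\sqrt{\ep^2+p^2}$. For $p\ge0$ the function $h_\ep'$ is decreasing and $ph_\ep'(p)\le1$. So, at $t=0$,
\[
|H^\ep|\le C+C\,h_\ep'\big(c\,\Phi'(u_0)\big)\,|\Phi''(u_0)|
\]
on the support of $\n g_0$, and $H^\ep=0$ elsewhere. The integral is bounded by the coarea formula, because $\Phi''$ changes sign only once.

\vskip6pt\noindent{\bf The exceptional set.}
Define
\[
J_\ep(s)=\int_0^\infty\int_{M^{\ep,s}_t}(1+|\vec H|)\,\phi\ e^{-|x|-|z|-t}\,d\Ha^N dt .
\]
Integrating first in $s$, we find
\[
\int_\R J_\ep(s)\,ds=2C_0\int_0^\infty\int_{\R^N}(1+|H^\ep|)\,e^{-|x|-t}\,dx\,dt\le C .
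\]
So, along a sequence $\ep_j\to0$, the measures $J_{\ep_j}ds$ converge vaguely to a finite measure $\mathfrak m$. Let $\mathcal E_0$ be the set of $s$ for which there is no $\beta\in(0,1)$ such that
\begin{equation}\label{frost}
\mathfrak m([s-h,s+h])\le h^\beta\qquad\text{for all small }h>0 .
\end{equation}
By Vitali's covering lemma, $\Ha^\beta(\mathcal E_0)<\infty$ for every $\beta\in(0,1)$. Thus $\mathcal E_0$ has dimension zero. We let $\mathcal E$ consist of $\mathcal E_0$ and of the local extreme values of $g$ on $\R^N\times(0,\infty)$. There are only countably many of the latter.

When $s$ varies, the graph moves with normal speed at most $\phi$. The first variation formula gives, for $s<s'$ and any test function $\zeta(x,z,t)$ with spatial gradient $D\zeta$,
\begin{equation}\label{close}
\int_0^\infty\Big|\int_{M_t^{\ep,s'}}\zeta-\int_{M_t^{\ep,s}}\zeta\,\Big|\,dt\le\sup\Big[(|\zeta|+|D\zeta|)\,e^{|x|+|z|+t}\Big]\int_s^{s'}J_\ep .
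\end{equation}

\vskip6pt\noindent{\bf The Brakke flow.}
Fix $s\in I\setminus\mathcal E$. A subsequence of the flows $M^{\ep_j,s}_t$ converges to an integral Brakke flow starting from $|\Gamma^s_0\times\R|$. A vertical translation by $z_0$ changes $s$ by $\ep_jz_0$, and $\mathfrak m(\{s\})=0$. So \eqref{close} shows that the limit is invariant under vertical translations for almost every $t$. After a change at countably many times, it has the form $\mu_t\times\R$, where $\mu$ is an integral Brakke flow in $\R^N$; see \cite[Section 8]{I2}.

Since $g^\ep\to g$, the support of $\mu$ in $\{t>0\}$ is contained in $\Gamma^s$. Conversely, let $X\in\Gamma^s$. Since $s$ is not a local extreme value, $g-s$ takes both signs in every neighborhood of $X$. Hence there are points $X_j\to X$ with $g^{\ep_j}(X_j)=s$, and $X$ lies in the support of $\mu$.

\vskip6pt\noindent{\bf Every point is simple.}
Fix $X_0\in\Gamma^s$; constants may now depend on $s$ and $X_0$. Translate and rescale so that $X_0$ is the space-time origin and the initial time is $-1$. We apply Lemma \ref{criterion} to $\mu\times\R$. Its Gaussian area $\F_\infty(t)$ decreases, as $t\uparrow0$, to a limit $\Theta\ge1$.

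The Jacobi field at the level $s$ itself may be too large, so we use a nearby level. Take $\beta$ from \eqref{frost}. For a large integer $L$, define $h$ by $h^\beta=e^{-(N+4)L}$. Choose $j=j(L)$ so large that the following hold.
\begin{itemize}
\item $\int_s^{s+h}J_{\ep_j}\le2h^\beta$.
\item The Gaussian area of $M^{\ep_j,s}_t$ differs from $\F_\infty$ by at most $e^{-3L}$ in $L^1(-1,-e^{-L-1})$.
\item For all $\tau\in[0,L]$, the dilations by $e^{\tau/2}$ of $M^{\ep_j,s}$ and of $\mu\times\R$ are within $1/L$ of each other, in a fixed metric for the weak convergence of space-time measures.
\end{itemize}
Pick $s'\in[s,s+h]$ with $J_{\ep_j}(s')\le2/h$. Let $\M_L$ be the flow $M_t^{\ep_j,s'}$, and let $\F$ be its Gaussian area. It satisfies \eqref{H1} by \eqref{initial}.

For $-1\le t\le-e^{-L-1}$, the supremum in \eqref{close} with $\zeta=\rho$ is at most $Ce^{(N+1)L/2}$. Therefore
\[
\int_{-1}^{-e^{-L-1}}|\F-\F_\infty|\,dt\le Ce^{-3L},\qquad
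\int_{-1}^{-e^{-L-1}}\int_{M_t^{\ep_j,s'}}\phi\,\rho\ dt\le\frac{Ce^{(N+1)L/2}}h .
\]
So there is $t_*\in[-e^{-L},-e^{-L-1}]$ at which $\F(t_*)\ge\Theta-Ce^{-2L}$ and \eqref{H2} holds, with $\omega$ independent of $L$. We stop $\M_L$ at $t_*$. Then
\[
\int_{-1}^{t_*}\big(\F(t)-\F(t_*)\big)\frac{dt}{|t|}\le\int_{-1}^{t_*}\big(\F_\infty(t)-\Theta\big)\frac{dt}{|t|}+C=o(L),
\]
which proves (i).

For (ii), dilate $M^{\ep_j,s}$ and $M^{\ep_j,s'}$ by $e^{\tau/2}$, where $0\le\tau\le L$. By \eqref{close}, the space-time integrals of a fixed test function over the two dilated flows differ by at most $Ce^{(N+3)L/2}h^\beta$, which tends to zero. Together with the third property of $j(L)$, this gives (ii).

Hence the origin is a simple point of $\mu\times\R$. The tangent flows of $\mu\times\R$ are the products $W\times\R$, where $W$ is a tangent flow of $\mu$. If such a product is a regular shrinker of multiplicity one in $\R^{N+1}$, then $W$ is one in $\R^N$. So $X_0$ is a simple point of $\mu$.\qed

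\vskip8pt\noindent{\bf Proof of Corollary \ref{flat}.}
The first assertion follows from Definition \ref{simple}. In the second case, some tangent flow is a hyperplane of multiplicity one, so $\Theta=1$. Then $\rr$ is bounded below at points of the approximating graphs that converge to $X_0$. By Lemma \ref{white}, these graphs converge smoothly, as a single sheet, in a full neighborhood of $X_0$.\qed

\subsection{Proof of Theorem \ref{instab}}

Translate and rescale so that the given point is the space-time origin and the initial time is $-1$. We apply Lemma \ref{criterion} with $n=N-1$, taking for $\M_L$ the flow itself up to time $-e^{-L}$. Conditions \eqref{entropy} and \eqref{H1} hold because the flow is smooth, closed and embedded. The maximum principle gives $\phi\ge1$. Since $\rho\le|t|^{-n/2}$, the growth assumption gives \eqref{H2}. Condition (i) holds because $\F$ decreases to a limit that is at least one, and (ii) is trivial.\qed

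\begin{thebibliography}{99}

\bibitem{Al} M.~Alfaro, {\it The singular limit of a chemotaxis-growth system with general initial data}, arXiv:0909.2944.

\bibitem{BK} R.~H.~Bamler and B.~Kleiner, {\it On the multiplicity one conjecture for mean curvature flows of surfaces}, arXiv:2312.02106.

\bibitem{BHLM} A.~Bonami, D.~Hilhorst, E.~Logak and M.~Mimura, {\it Singular limit of a chemotaxis-growth model}, Adv. Differential Equations {\bf 6} (2001), 1173--1218.

\bibitem{CGG} Y.-G.~Chen, Y.~Giga and S.~Goto, {\it Uniqueness and existence of viscosity solutions of generalized mean curvature flow equations}, J. Differential Geom. {\bf 33} (1991), 749--786.

\bibitem{CCMS} O.~Chodosh, K.~Choi, C.~Mantoulidis and F.~Schulze, {\it Mean curvature flow with generic initial data}, Invent. Math. {\bf 237} (2024); arXiv:2003.14344.

\bibitem{CMS} O.~Chodosh, C.~Mantoulidis and F.~Schulze, {\it Mean curvature flow with generic low-entropy initial data II}, arXiv:2309.03856.

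\bibitem{CM} T.~H.~Colding and W.~P.~Minicozzi II, {\it Generic mean curvature flow I; generic singularities}, Ann. of Math. {\bf 175} (2012), 755--833.

\bibitem{EH} K.~Ecker and G.~Huisken, {\it Mean curvature evolution of entire graphs}, Ann. of Math. {\bf 130} (1989), 453--471.

\bibitem{ESS} L.~C.~Evans, H.~M.~Soner and P.~E.~Souganidis, {\it Phase transitions and generalized motion by mean curvature}, Comm. Pure Appl. Math. {\bf 45} (1992), 1097--1123.

\bibitem{ES1} L.~C.~Evans and J.~Spruck, {\it Motion of level sets by mean curvature I}, J. Differential Geom. {\bf 33} (1991), 635--681.

\bibitem{ES4} L.~C.~Evans and J.~Spruck, {\it Motion of level sets by mean curvature IV}, J. Geom. Anal. {\bf 5} (1995), 77--114.

\bibitem{Fe} H.~Federer, {\it Geometric measure theory}, Springer, 1969.

\bibitem{HW} Y.~Han and Z.~Wang, {\it Singularities of mean curvature flow with bounded total curvature II: multiplicity one}, arXiv:2611.29956.

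\bibitem{Hu} G.~Huisken, {\it Asymptotic behavior for singularities of the mean curvature flow}, J. Differential Geom. {\bf 31} (1990), 285--299.

\bibitem{I1} T.~Ilmanen, {\it Convergence of the Allen--Cahn equation to Brakke's motion by mean curvature}, J. Differential Geom. {\bf 38} (1993), 417--461.

\bibitem{I2} T.~Ilmanen, {\it Elliptic regularization and partial regularity for motion by mean curvature}, Mem. Amer. Math. Soc. {\bf 108} (1994), no.~520.

\bibitem{I3} T.~Ilmanen, {\it Singularities of mean curvature flow of surfaces}, preprint (1995); arXiv:2601.21133.

\bibitem{LW} H.~Li and B.~Wang, {\it On Ilmanen's multiplicity-one conjecture for mean curvature flow with type-I mean curvature}, J. Eur. Math. Soc. {\bf 24} (2022), 37--135.

\bibitem{Me} U.~Menne, {\it Second order rectifiability of integral varifolds of locally bounded first variation}, J. Geom. Anal. {\bf 23} (2013), 709--763.

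\bibitem{Pa} J.~Park, {\it Non-genericity of mean curvature flow singularities modeled on area-minimizing quadratic cones}, arXiv:2612.34313.

\bibitem{SS} R.~Schoen and L.~Simon, {\it Regularity of stable minimal hypersurfaces}, Comm. Pure Appl. Math. {\bf 34} (1981), 741--797.

\bibitem{SSY} R.~Schoen, L.~Simon and S.-T.~Yau, {\it Curvature estimates for minimal hypersurfaces}, Acta Math. {\bf 134} (1975), 275--288.

\bibitem{Si} L.~Simon, {\it Lectures on geometric measure theory}, Proc. Centre Math. Anal. Austral. Nat. Univ. {\bf 3} (1983).

\bibitem{Su} A.~Sun, {\it Local entropy and generic multiplicity one singularities of mean curvature flow of surfaces}, J. Differential Geom. {\bf 124} (2023).

\bibitem{UL} A.~Ullrich and T.~Laux, {\it Generic level sets in mean curvature flow are BV solutions}, arXiv:2301.01097.

\bibitem{W1} B.~White, {\it The size of the singular set in mean curvature flow of mean-convex sets}, J. Amer. Math. Soc. {\bf 13} (2000), 665--695.

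\bibitem{W2} B.~White, {\it The nature of singularities in mean curvature flow of mean-convex sets}, J. Amer. Math. Soc. {\bf 16} (2003), 123--138.

\bibitem{W3} B.~White, {\it A local regularity theorem for mean curvature flow}, Ann. of Math. {\bf 161} (2005), 1487--1519.

\bibitem{Wi} N.~Wickramasekera, {\it A general regularity theory for stable codimension 1 integral varifolds}, Ann. of Math. {\bf 179} (2014), 843--1007.

\end{thebibliography}
\end{document}
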